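# Convex Cores of Complex Hyperbolic Manifolds and Limits of Spherical CR Uniformizations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $C$ be the convex core of a noncompact convex cocompact complex hyperbolic manifold of complex dimension $n\ge2$, and let $C_r$ be its $r$-neighbourhood. We prove that $\operatorname{vol}C_r/\cosh^{2n}r$ does not decrease with $r$. Thus, unlike in real hyperbolic geometry, a large core cannot have a small boundary. We deduce a finiteness theorem and a gap for the critical exponent whose hypotheses concern only the boundary. We also show that, on a closed manifold, a limit of spherical CR structures uniformized by convex cocompact groups is again such a structure. In particular, the complex hyperbolic quasi-Fuchsian structures on a circle bundle over a surface fill whole connected components of the space of spherical CR structures.

## 1. Introduction

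This article answers the following question in the negative: Can a convex cocompact complex hyperbolic manifold of complex dimension $n\ge2$ become arbitrarily large, or degenerate, while its boundary stays under control?

A real hyperbolic manifold can. Cut a closed manifold along a nonseparating totally geodesic hypersurface and glue many copies in a row. The resulting convex cores have the same boundary and unbounded volume, and their critical exponents tend to that of a lattice. In quaternionic hyperbolic geometry, such behaviour of the exponent is excluded by property (T) [Cor]. The group $\mathrm{PU}(n,1)$ does not have property (T), and for $n=2,3$ it has discrete subgroups with exponents less than, but arbitrarily close to, $2n$ [DL].

Our main result is the inequality
$$\operatorname{area}\partial C_r\ge2n\tanh r\cdot\operatorname{vol}C_r$$
for the neighbourhoods of the convex core (Theorem 2.2.1). It holds whatever the topology of the core. It follows that only finitely many manifolds are compatible with given bounds near the boundary (Theorem 2.3.3), and that convex cocompact uniformizability is a closed condition on a spherical CR structure (Theorem 3.3). This gives a test for discreteness: a deformation of a convex cocompact group remains discrete and faithful for as long as the CR structure at infinity can be deformed along with it (Corollary 3.4).

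The closest earlier result we know is the theorem of Burns, proved by Ramachandran in the appendix to [Kap]: for $n\ge3$, a complex hyperbolic manifold with a compact boundary component at infinity is geometrically finite. It gives no explicit estimate and does not cover $n=2$. The uniformization theorems of [CCY] require a positive CR Yamabe invariant, which we do not assume. Our analytic tool, Lemma 4.1, is not new. It is a case of X. Wang's Kähler version [Wan] of an inequality of Ros [Ros], and we include its proof. What is new is the application to convex cores and its consequences.

We have not seen the question above stated in print. The related listed problem is Yue's conjecture that convex cocompact groups other than lattices have exponent at most $2n-1$ (see [Kap]). We do not settle that conjecture: the gap in Corollary 2.2.3 depends on the size of the boundary.

## 2. The Core and the Peel

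In this section, we state the main inequality and derive the finiteness theorem from it.

**2.1. Notation and Background.** Throughout, $n\ge2$. We write $\mathbb H$ for the complex hyperbolic space of complex dimension $n$ with sectional curvature in $[-4,-1]$, $\mathbb S$ for its ideal boundary, and $G$ for $\mathrm{PU}(n,1)$. We fix $o\in\mathbb H$ and denote by $b(\rho)$ the volume of a ball of radius $\rho$.

Let $\Gamma\subset G$ be discrete and torsion-free, with limit set $\Lambda$ and domain of discontinuity $\Omega:=\mathbb S\setminus\Lambda$. We put
$$M:=\mathbb H/\Gamma,\qquad\overline M:=(\mathbb H\cup\Omega)/\Gamma,\qquad\iota_\Gamma(x):=\inf_{1\ne\gamma\in\Gamma}\operatorname{dist}(x,\gamma x).$$
The function $\iota_\Gamma$ is $2$-Lipschitz if $\Gamma\neq1$. We call $\Gamma$ *convex cocompact* if $\overline M$ is compact and $\Omega\ne\varnothing$. So, for us, such a group is torsion-free and is not a lattice.

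A *core* of $M$ is a compact set $C=\widetilde C/\Gamma$, where $\widetilde C\ne\mathbb H$ is nonempty, closed, convex, and $\Gamma$-invariant. The closed $r$-neighbourhood $C_r=\widetilde C_r/\Gamma$ is again a core. The set $C_1\setminus C$ is the *peel* of $C$.

We use the following standard facts (see [Bow], [Kap]).

- The group $\Gamma$ is convex cocompact if and only if $M$ has a core. In that case, the ideal boundary of $\widetilde C$ is $\Lambda$, the closed convex hull of any orbit defines a core, and all nontrivial elements of $\Gamma$ are loxodromic. The stabilizer of the axis of such an element is cyclic.
- (Margulis lemma.) There is $\mu_0>0$ such that two loxodromic elements of a discrete group that move the same point by less than $\mu_0$ have the same axis.
- ([And], [Bow, Section 2.5].) There is $\sigma>0$ such that the closed convex hull of any set $Q\subset\mathbb H$ containing $o$ lies in the $\sigma$-neighbourhood of the union of the segments $[o,x]$, $x\in Q$.
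- (Convergence property.) If $\gamma_k\in G$ and $\gamma_ko\to\xi\in\mathbb S$, then there is $\eta\in\mathbb S$ such that a subsequence of the $\gamma_k$'s tends to $\xi$ uniformly on compact subsets of $\mathbb S\setminus\{\eta\}$.

**2.1.1. Lemma** (folklore). *Let $\Gamma$ be convex cocompact and let $\alpha:\Gamma\to G$ be a homomorphism sufficiently close to the inclusion. Then $\alpha$ is injective, $\alpha\Gamma$ is convex cocompact, and there is an $\alpha$-equivariant diffeomorphism $\Phi_\alpha:\mathbb H\cup\Omega\to\mathbb H\cup\Omega_\alpha$, where $\Omega_\alpha$ is the domain of discontinuity of $\alpha\Gamma$. As $\alpha$ tends to the inclusion, $\Phi_\alpha$ tends to the identity smoothly on compact sets.*

**Proof.** Put $N:=\mathbb H\cup\Omega$. Flat $G$-bundles over the compact manifold $N/\Gamma$ with nearby holonomies are isomorphic, as in the proof of the Ehresmann–Thurston principle [Gol]. Explicitly, there are smooth maps $s_\alpha:N\to G$, tending to $1$ smoothly on compact sets, such that $s_\alpha(\gamma x)=\alpha(\gamma)s_\alpha(x)\gamma^{-1}$. The map $\Phi_\alpha(x):=s_\alpha(x)x$ is $\alpha$-equivariant and sends $\mathbb H$ into $\mathbb H$ and $\Omega$ into $\mathbb S$. By cocompactness, it is a local diffeomorphism for $\alpha$ close to the inclusion.

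Any neighbourhood of $\xi\in\mathbb S$ in $\mathbb H\cup\mathbb S$ contains the unit balls centred at the points of $\mathbb H$ close enough to $\xi$. Hence, by cocompactness, the closed balls of some fixed radius are compact in the metric pulled back by $\Phi_\alpha$. This metric is therefore complete, and $\Phi_\alpha:\mathbb H\to\mathbb H$ is a diffeomorphism. Being a local diffeomorphism injective on the interior, $\Phi_\alpha$ is injective on $N$.

So, $\Gamma$ acts through $\alpha$ freely, properly, and cocompactly on $\Phi_\alpha N$. The quotient is open and closed in the connected manifold $(\mathbb H\cup\Omega_\alpha)/\alpha\Gamma$, hence equal to it. ∎

**2.2. The Inequality.** We state the inequality here and postpone its proof to Sections 4 and 5.

**2.2.1. Theorem.** *For every core $C$, the function $\operatorname{vol}C_r/\cosh^{2n}r$ is nondecreasing in $r\ge0$. Equivalently,*
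$$\operatorname{area}\partial C_r\ge2n\tanh r\cdot\operatorname{vol}C_r\qquad\text{for all }r>0.$$

Thus, $C$ takes up at most the fraction $\cosh^{-2n}r$ of the volume of $C_r$. Since $\cosh^{2n}1>2$, we obtain in particular
$$\operatorname{vol}C_1\le2\operatorname{vol}(C_1\setminus C).\tag1$$

**2.2.2. Remark.** If $C$ is a closed totally geodesic complex hypersurface, then $\operatorname{vol}C_r=c(\cosh^{2n}r-1)$ for some $c>0$. The ratio of the two sides of the inequality is then $1-\cosh^{-2n}r$. So, one can neither increase $2n$ nor replace $\tanh r$ by $\tanh(r+\eta)$ with $\eta>0$.

**2.2.3. Corollary.** *For every $v$, there is $\eta=\eta(n,v)>0$ with the following property. If $M$ has a core whose peel has volume at most $v$, then the critical exponent $\delta$ of $\Gamma$ is at most $2n-\eta$.*

**Proof.** We can assume that $\delta\ge n$. Then the bottom of the spectrum of $M$ equals $\delta(2n-\delta)$ by [Cor]. For a geometrically finite manifold of infinite volume, pinched negative curvature, and dimension at least $3$, it is shown in [Ham] that the bottom of the spectrum has a positive lower bound depending only on the dimension, the pinching, and an upper bound for the volume of the $1$-neighbourhood of the convex core. The convex core lies in every core, so this volume is at most $2v$ by (1). ∎

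**2.3. Cores with Bounded Peel.** We say that a core $C$ is *$(v,\varepsilon)$-bounded* if $\operatorname{vol}(C_1\setminus C)\le v$ and $\iota_\Gamma\ge\varepsilon$ on $\widetilde C_1\setminus\widetilde C$. Nothing is assumed about $C$ itself.

**2.3.1. Proposition.** *There are $\ell_0,R_0>0$, depending only on $n,v,\varepsilon$, such that, for every $(v,\varepsilon)$-bounded core $C$, we have $\iota_\Gamma\ge\ell_0$ on $\mathbb H$ and $\operatorname{diam}C\le R_0$.*

**Proof.** We use the idea of [Gro] that, in real dimension at least $4$, a deep Margulis tube has large volume.

The nearest point projection onto $\widetilde C_1$ is equivariant and $1$-Lipschitz. Hence, $\iota_\Gamma\ge\varepsilon$ outside $\widetilde C_1$. Put $\mu:=\min(\varepsilon,\mu_0,1)$ and fix an integer $m>2v/b(\mu/4)$.

Let $\gamma$ generate the stabilizer of the axis $A$ of a nontrivial element of $\Gamma$, and let $\ell$ be the translation length of $\gamma$. We put $\iota:=\iota_{\langle\gamma\rangle}$ and $T:=\{x\in\mathbb H\mid\iota(x)<\mu\}$. Then $T\subset\widetilde C_1$. By the Margulis lemma, an element $g\in\Gamma$ with $gT\cap T\ne\varnothing$ preserves $A$. So, $T/\langle\gamma\rangle$ embeds in $C_1$, and (1) gives
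$$\operatorname{vol}\big(T/\langle\gamma\rangle\big)\le2v.\tag2$$

Write $\gamma=a_\ell u$. Here $a_t$ is the transvection of length $t$ along $A$, and $u$ belongs to the pointwise stabilizer $U$ of $A$ in $G$, a compact group commuting with the $a_t$'s. Let $A_m$ be the closed $m$-neighbourhood of $A$. It is compact modulo the $a_t$'s. Hence, there are $t_0>0$ and a neighbourhood $W$ of $1$ in $U$ such that the elements of $W$ and the $a_t$'s with $0\le t\le t_0$ move every point of $A_m$ by less than $\mu/4$. By the pigeonhole principle, there is $k_0$ such that every element of $U$ has its $k$th power in $W$ for some $1\le k\le k_0$. The number $\ell_0:=t_0/k_0$ depends only on $n,m,\mu$.

Suppose that $\ell<\ell_0$. Then $\iota<\mu/2$ on $A_m$. Let $L$ be the complex geodesic containing $A$, and put
$$L_j:=\{x\in\mathbb H\mid\operatorname{dist}(x,L)=j\},\qquad j=1,\dots,m.$$
Each $L_j$ meets $A_m$. It is connected, being an $S^{2n-3}$-bundle over $L$. The element $\gamma$ acts on $L$ as a hyperbolic translation, and the projection onto $L$ is $\gamma$-equivariant and $1$-Lipschitz. Therefore, $\iota$ is unbounded on $L_j$, and we can find $x_j\in L_j$ with $\iota(x_j)=\mu/2$.

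The open ball of radius $\mu/4$ centred at $x_j$ lies in $T$ and embeds in $T/\langle\gamma\rangle$. The images of these $m$ balls are disjoint because $\operatorname{dist}(-,L)$ is $\gamma$-invariant. This contradicts (2). Hence, $\ell\ge\ell_0$, which proves the first assertion.

Put $\rho:=\min(\ell_0/2,1)$. The open balls of radius $\rho$ centred in $C$ are embedded and lie in $C_1$. By convexity, a shortest path in $M$ between two points of $C$ lies in $C$. If its length is $l$, it carries the centres of at least $l/(2\rho)$ disjoint such balls. By (1), $l\le R_0:=4\rho v/b(\rho)$. ∎

**2.3.2. Proposition.** *Let the manifolds $\mathbb H/\Gamma_i$ have $(v,\varepsilon)$-bounded cores $C^i$ with $o\in\widetilde C^i$. After passing to a subsequence, the $\Gamma_i$'s converge in the Chabauty topology to a convex cocompact group $\Gamma$, and there are isomorphisms $\alpha_i:\Gamma\to\Gamma_i$ tending to the inclusion. In particular, $\overline M_i$ is diffeomorphic to $\overline M$ for large $i$.*

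**Proof.** We can assume that $\Gamma_i\to\Gamma$ and $\widetilde C^i\to\widetilde C$ in the Chabauty topologies. By Proposition 2.3.1, every nontrivial element of $\Gamma_i$, and hence of $\Gamma$, moves every point by at least $\ell_0$. So, $\Gamma$ is discrete and torsion-free. Also,

$(*)$ a sequence $\gamma_i\in\Gamma_i$ tending to $1$ is eventually equal to $1$.

Let $B$ be the closed ball of radius $R_0$ centred at $o$. The set $\widetilde C$ is closed, convex, and $\Gamma$-invariant. From $\widetilde C^i\subset\Gamma_iB$, we obtain $\widetilde C\subset\Gamma B$. Within distance $R_0+1$ from $o$, there is a point at distance $1$ from $\widetilde C^i$. Hence, $\widetilde C\ne\mathbb H$, and $\Gamma$ is convex cocompact.

As $\Gamma=\pi_1\overline M$, it has a finite presentation whose generators include all $s\in\Gamma$ with $\operatorname{dist}(o,so)\le2R_0+1$. For each generator $s$, choose $\alpha_i(s)\in\Gamma_i$ tending to $s$. By $(*)$, this defines a homomorphism $\alpha_i:\Gamma\to\Gamma_i$ for large $i$. It is injective by Lemma 2.1.1.

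Dividing the segments $[o,\gamma o]\subset\widetilde C^i$ into parts of length at most $1$, we see that $\Gamma_i$ is generated by its elements that move $o$ by at most $2R_0+1$. Any sequence $\gamma_i$ of such elements has a subsequence tending to a generator $s$, and then $\gamma_i=\alpha_i(s)$ eventually, by $(*)$. So, $\alpha_i$ is surjective for large $i$. The last assertion follows from Lemma 2.1.1. ∎

After conjugation, any sequence of $(v,\varepsilon)$-bounded cores satisfies the hypotheses of Proposition 2.3.2. This proves the following theorem.

**2.3.3. Theorem.** *For given $n,v,\varepsilon$, there are only finitely many diffeomorphism types of manifolds $\overline M$ such that $M$ has a $(v,\varepsilon)$-bounded core.* ∎

**2.3.4. Remark.** The real analogues of (1), Corollary 2.2.3, and Theorem 2.3.3 are false in every dimension. The manifolds glued in a row in Section 1 exist by [Mil]. They have isometric peels and a common lower bound for the injectivity radius.

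## 3. The Peel Seen from Infinity

In this section, we show that a convergent sequence of CR structures at infinity produces cores with uniformly bounded peels.

Let $Y$ be a closed connected manifold of dimension $2n-1$ with universal cover $\widetilde Y$. A *spherical CR structure* on $Y$ is given by a pair $(D,h)$, where $h:\pi_1Y\to G$ is a homomorphism and $D:\widetilde Y\to\mathbb S$ is an $h$-equivariant local diffeomorphism. We denote by $\mathcal D$ the space of such pairs, with smooth convergence of $D$ on compact sets and pointwise convergence of $h$. We say that $\Gamma$ *uniformizes* $(D,h)$ if $h(\pi_1Y)\subset\Gamma$, $D\widetilde Y\subset\Omega$, and the induced map $Y\to\Omega/\Gamma$ is a diffeomorphism.

Until the end of the proof of Theorem 3.3, we fix a sequence $(D_i,h_i)\to(D,h)$ in $\mathcal D$ such that $(D_i,h_i)$ is uniformized by a convex cocompact group $\Gamma_i$. We pass to subsequences without changing the notation. The following two facts will be used repeatedly.

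(a) *If $\gamma\in\Gamma_i$ and $\gamma D_ix=D_iy$, then $y=gx$ and $\gamma=h_i(g)$ for some $g\in\pi_1Y$.* Indeed, $Y\to\Omega_i/\Gamma_i$ is injective and $\Gamma_i$ acts freely on $\Omega_i$.

(b) *If $\xi_i\in\mathbb S$ and $\xi_i\to Dy$, then, for large $i$, we have $\xi_i=D_iy_i$ with $y_i\to y$.* This follows from the inverse function theorem.

**3.1. Lemma.** *For every compact set $B\subset\mathbb H$, there is $\varepsilon>0$ such that $\iota_{\Gamma_i}\ge\varepsilon$ on $B$ for large $i$. No sequence $\gamma_io$ with $\gamma_i\in\Gamma_i$ accumulates at a point of $D\widetilde Y$.*

**Proof.** Let $\gamma_i\in\Gamma_i$ tend to $1$ and let $x\in\widetilde Y$. By (b) and (a), $\gamma_i=h_i(g_i)$ with $g_ix\to x$. So, $\gamma_i=1$ eventually. Hence, some open neighbourhood $W$ of $1$ in $G$ contains no nontrivial element of $\Gamma_i$ for large $i$.

If the first assertion fails, there are nontrivial $\gamma_i\in\Gamma_i$ tending to an element $\gamma$ that fixes a point of $\mathbb H$. As $\gamma$ lies in a compact group, $\gamma^k\in W$ for some $k\ge1$. Then $\gamma_i^k=1$ for large $i$, although $\Gamma_i$ is torsion-free.

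Now suppose that $\gamma_io\to Dy$. Since $D\widetilde Y$ is open, the convergence property provides $x\in\widetilde Y$ with $\gamma_iD_ix\to Dy$. By (b) and (a), $\gamma_i=h_i(g_i)$ with $g_ix\to y$. So, $g_i$ is eventually constant and $\gamma_i$ converges in $G$. This contradicts $\gamma_io\to Dy\in\mathbb S$. ∎

Let $\widetilde C^i$ be the closed convex hull of $\Gamma_io$, and let $C^i$ be the corresponding core.

**3.2. Lemma.** *There are $v,\varepsilon>0$ such that $C^i$ is $(v,\varepsilon)$-bounded for large $i$.*

**Proof.** Fix a compact set $K\subset\widetilde Y$ that projects onto $Y$. Then $\Gamma_iD_iK=\Omega_i$.

Take $x\in\widetilde C^i_1\setminus\widetilde C^i$, let $p\in\widetilde C^i$ be the point closest to $x$, and let $\xi\in\mathbb S$ be the end of the ray from $p$ through $x$. This ray is not contained in $\widetilde C^i$. By convexity, $\xi$ is not an ideal point of $\widetilde C^i$, that is, $\xi\in\Omega_i$. Moving $x$ by an element of $\Gamma_i$, we can assume that $\xi\in D_iK$.

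We claim that then $\operatorname{dist}(o,p)\le R$ for large $i$, with $R$ independent of $i$ and $x$. Otherwise, there are such $p_i,\xi_i$ with $\operatorname{dist}(o,p_i)\to\infty$ and $\xi_i\to\xi_\infty\in DK$. Since $o\in\widetilde C^i$, the angle at $p_i$ between $o$ and $\xi_i$ is at least $\pi/2$. As the curvature is at most $-1$, the point $p_i$ is within a universal distance of the ray from $o$ to $\xi_i$. So, $p_i\to\xi_\infty$. On the other hand, $p_i$ is within distance $\sigma$ of a segment $[o,\gamma_io]$ with $\gamma_i\in\Gamma_i$. It follows that $\gamma_io\to\xi_\infty$, contrary to Lemma 3.1.

Thus, the peel of $C^i$ lies in the image of the closed ball of radius $R+1$ centred at $o$. We put $v:=b(R+1)$ and take $\varepsilon$ from Lemma 3.1. ∎

**3.3. Theorem.** *The spherical CR structures uniformized by convex cocompact groups form a closed subset of $\mathcal D$.*

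**Proof.** By Lemma 3.2, Proposition 2.3.2 applies. It provides a convex cocompact limit $\Gamma$ of the $\Gamma_i$'s and isomorphisms $\alpha_i:\Gamma\to\Gamma_i$. We show that $\Gamma$ uniformizes $(D,h)$.

For $g\in\pi_1Y$, we have $h(g)=\lim h_i(g)\in\Gamma$. By the diagonal argument, every point of $\Lambda$ is an accumulation point of some sequence $\gamma_io$ with $\gamma_i\in\Gamma_i$. So, $D\widetilde Y\subset\Omega$ by Lemma 3.1, and $D$ induces a local diffeomorphism $Y\to\Omega/\Gamma$.

Suppose that $\gamma Dx=Dy$, where $\gamma=\lim\gamma_i$ with $\gamma_i\in\Gamma_i$. By (b) and (a), $y$ is a limit of points in the closed orbit $\pi_1Y\cdot x$. Hence, $y$ lies in this orbit, and $Y\to\Omega/\Gamma$ is injective.

Finally, $\Omega/\Gamma$ is connected, being diffeomorphic to $\Omega_i/\Gamma_i\simeq Y$. The image of $Y$ is open and compact, so it is all of $\Omega/\Gamma$. ∎

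Let $q:\pi_1Y\to\Delta$ be an epimorphism of groups. We denote by $\mathcal D_q\subset\mathcal D$ the closed set of pairs $(D,h)$ with $\ker h\supset\ker q$. We denote by $\mathcal U_q\subset\mathcal D_q$ the set of pairs such that $\ker h=\ker q$ and $h(\pi_1Y)$ is a convex cocompact group uniformizing $(D,h)$.

**3.4. Corollary.** *The set $\mathcal U_q$ is open and closed in $\mathcal D_q$.*

**Proof.** In the proof of Theorem 3.3, both $h_i(g)$ and $\alpha_ih(g)$ lie in $\Gamma_i$ and tend to $h(g)$. Applying $(*)$ to finitely many generators $g$ of $\pi_1Y$, we obtain $h_i=\alpha_ih$ for large $i$. If $(D_i,h_i)\in\mathcal U_q$, it follows that $\ker h=\ker q$ and $h(\pi_1Y)=\Gamma$. So, $\mathcal U_q$ is closed.

Let $(D',h')\in\mathcal D_q$ be close to $(D,h)\in\mathcal U_q$. Then $h'=\alpha h$, where $\alpha$ is close to the inclusion of $\Gamma:=h(\pi_1Y)$. By Lemma 2.1.1, the pair $(\Phi_\alpha D,h')$ belongs to $\mathcal U_q$ and is close to $(D,h)$. Composing $D'$ with the local inverses of $\Phi_\alpha D$, we obtain a $\pi_1Y$-equivariant map $\varphi:\widetilde Y\to\widetilde Y$, $C^1$-close to the identity, such that $D'=\Phi_\alpha D\varphi$. It induces a diffeomorphism of $Y$. Hence, $(D',h')\in\mathcal U_q$. ∎

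For $q$ the identity, $\mathcal D_q=\mathcal D$ and there is no restriction on the holonomy. The restriction also disappears for the ideal boundaries of disc bundles.

**3.5. Corollary.** *Let $n=2$, let $Y$ be an oriented circle bundle over a closed oriented surface $\Sigma$ of genus $g\ge2$, and let $q:\pi_1Y\to\pi_1\Sigma$ be induced by the projection. Then $\mathcal U_q$ is a union of connected components of $\mathcal D$.*

**Proof.** The kernel of $q$ is generated by the class $z$ of the fibre, which is central. By Corollary 3.4, it suffices to show that $h'(z)=1$ for all $h'$ close to $h$, where $(D,h)\in\mathcal U_q$. Suppose that $h_i\to h$ and $h_i(z)\ne1$ for all $i$.

Choose $a,c\in\pi_1Y$ such that the loxodromic elements $h(a),h(c)$ have four distinct fixed points in $\mathbb S$. For large $i$, the same is true of $h_i(a),h_i(c)$, and their four fixed points are fixed by $h_i(z)$. These points correspond to pairwise nonorthogonal eigenvectors of a lift of $h_i(z)$ to $\mathrm U(2,1)$. The eigenvalues satisfy $\lambda_j\overline\lambda_k=1$ for $j\ne k$, so they are all equal. As $h_i(z)\ne1$, the four points lie on the boundary of a complex geodesic $L_i$, and $h_i(z)$ is a rotation about $L_i$. Since $z$ is central, $h_i(\pi_1Y)$ preserves $L_i$.

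The $L_i$'s converge to the complex geodesic $L$ containing the axis of $h(a)$. So, $\Gamma:=h(\pi_1Y)\simeq\pi_1\Sigma$ preserves $L$, and $Y\simeq\Omega/\Gamma$ is the unit normal bundle of the closed surface $L/\Gamma$. This bundle has Euler number $\pm(g-1)\ne0$ (see [GKL]). Hence, the first Betti number of $Y$ is $2g$, and $z^m$ lies in the commutator subgroup of $\pi_1Y$ for some $m\ge1$.

The stabilizer of $L_i$ is $\mathrm P\big(\mathrm U(1,1)\times\mathrm U(1)\big)$. It has the character $[X,\lambda]\mapsto\lambda^2/\det X$. Writing $h_i(z)=[1,\lambda]$, we obtain $\lambda^{2m}=1$. This is impossible for large $i$, because $1\ne h_i(z)\to h(z)=1$. ∎

**3.6. Remark.** We do not know whether the closed set in Theorem 3.3 is always open. The difficulty is that a small deformation of $h$ might fail to vanish on $\ker h$.

## 4. Weighing the Core: Some Kähler Geometry

In this section, we prove Theorem 2.2.1. The only properties of $\mathbb H$ we use are that it is complete, simply connected, and Kähler, of complex dimension $n\ge2$ and curvature at most $-1$. The theorem therefore holds in that generality.

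**4.1. Lemma** (see [Wan]). *Let $N$ be a compact Kähler manifold of complex dimension $n\ge2$, each of whose components has nonempty smooth boundary, and let $\nu$ be the outward unit normal. Suppose that $\langle\nabla_X\nu,X\rangle\ge\kappa|X|^2$ for all $X$ tangent to $\partial N$, where $\kappa>0$. Then $\operatorname{area}\partial N\ge2n\kappa\operatorname{vol}N$.*

**Proof.** Let $J$ be the complex structure. For a smooth function $u$, put
$$H:=\operatorname{Hess}u,\qquad H^+(X,X'):=\tfrac12\big(H(X,X')+H(JX,JX')\big).$$
Then $\operatorname{tr}H^+=\operatorname{tr}H=\Delta u$. We claim that
$$2\operatorname{div}H^+=d\Delta u.\tag3$$
In $\mathbb C^n$, we have $\operatorname{div}H=d\Delta u$. The tensor $H(J-,J-)$ has zero divergence there, because $\sum_k\partial_{e_k}\partial_{Je_k}=0$ for a real orthonormal basis $(e_k)$. This proves (3) in $\mathbb C^n$. On a Kähler manifold, $H^+$ is determined by $\partial\overline\partial u$ and does not involve the metric. So, (3) involves only the metric and its first derivatives. Around every point, there are holomorphic coordinates in which the metric is Euclidean to first order, and (3) follows.

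Let $u$ solve $\Delta u=1$ in $N$ with $u=0$ on $\partial N$. Regarding $H^+$ as an endomorphism, put $Z:=\nabla u-2H^+\nabla u$. By (3) and the inequality $|H^+|^2\ge(\operatorname{tr}H^+)^2/(2n)$,
$$\operatorname{div}Z=1-2\langle H^+,H\rangle=1-2|H^+|^2\le\frac{n-1}n.$$

On $\partial N$, we have $\nabla u=u_\nu\nu$. Hence, $H(X,X)=u_\nu\langle\nabla_X\nu,X\rangle$ for $X$ tangent to $\partial N$. Let $e_1,\dots,e_{2n-2}$ be an orthonormal basis of the orthogonal complement of $\nu$ and $J\nu$. Then
$$\langle Z,\nu\rangle=u_\nu\big(\Delta u-H(\nu,\nu)-H(J\nu,J\nu)\big)=u_\nu\sum_{k=1}^{2n-2}H(e_k,e_k)\ge2(n-1)\kappa u_\nu^2.$$
Since $\int_{\partial N}u_\nu=\operatorname{vol}N$, the divergence theorem and the Cauchy–Schwarz inequality give
$$\frac{n-1}n\operatorname{vol}N\ge2(n-1)\kappa\int_{\partial N}u_\nu^2\ge2(n-1)\kappa\frac{(\operatorname{vol}N)^2}{\operatorname{area}\partial N}.$$
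It remains to divide by $(n-1)\operatorname{vol}N>0$. ∎

The Riemannian counterpart of (3) contains a Ricci term, which has the wrong sign in negative curvature. Its absence here is what separates the complex case from the real one.

Let $C$ be a core, let $\mathbf g$ be the metric of $M$, and put $f:=\sinh\operatorname{dist}(-,C)$. The function $f$ is proper and unbounded. Its level sets need not be smooth, so we need an approximation, whose existence is proved in Section 5.

**4.2. Lemma.** *The function $f$ is of class $C^1$ on $M\setminus C$, with $|\nabla f|=\sqrt{1+f^2}$. For every compact set $P\subset M\setminus C$, there are smooth functions $f_j$ defined near $P$ and numbers $\eta_j\to0$ such that $f_j\to f$ in $C^1$ and $\operatorname{Hess}f_j\ge(f-\eta_j)\mathbf g$ on $P$.*

**Proof of Theorem 2.2.1.** Take $0<r_1<r_2$ and put $s_k:=\sinh r_k$. We apply Lemma 4.2 to $P:=\{s_1/2\le f\le2s_2\}$. For large $j$ and $s\in[s_1,s_2]$, the set
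$$N_j(s):=\{f\le s_1/2\}\cup\{x\in P\mid f_j(x)\le s\}$$
is a compact domain with smooth boundary $\{x\in P\mid f_j(x)=s\}$. Each of its components has nonempty boundary, since $M$ is connected and noncompact. In what follows, $o(1)$ tends to $0$ as $j\to\infty$, uniformly in $s$.

On $\partial N_j(s)$, we have $|\nabla f_j|=\sqrt{1+s^2}+o(1)$. For a unit vector $X$ tangent to $\partial N_j(s)$,
$$\langle\nabla_X\nu,X\rangle=\frac{\operatorname{Hess}f_j(X,X)}{|\nabla f_j|}\ge\frac s{\sqrt{1+s^2}}-o(1).$$
By the coarea formula and Lemma 4.1,
$$\frac d{ds}\operatorname{vol}N_j(s)=\int_{\partial N_j(s)}\frac1{|\nabla f_j|}\ge\Big(\frac{2ns}{1+s^2}-o(1)\Big)\operatorname{vol}N_j(s).$$
The level sets of $f$ in $M\setminus C$ have measure zero, so $\operatorname{vol}N_j(s_k)\to\operatorname{vol}C_{r_k}$. Integrating and passing to the limit, we obtain
$$\frac{\operatorname{vol}C_{r_2}}{\operatorname{vol}C_{r_1}}\ge\Big(\frac{1+s_2^2}{1+s_1^2}\Big)^n=\frac{\cosh^{2n}r_2}{\cosh^{2n}r_1}.$$
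The monotonicity extends to $r=0$ because $\operatorname{vol}C_r\to\operatorname{vol}C$ as $r\to0$.

Finally, $\operatorname{dist}(-,C)$ is $C^1$ with unit gradient outside $C$. Hence, $\frac d{dr}\operatorname{vol}C_r=\operatorname{area}\partial C_r$ for $r>0$, and the two forms of the theorem are equivalent. ∎

## 5. Weighing the Core: Some Elementary Convexity

In this section, we prove Lemma 4.2. Both ingredients are known: the convexity estimate is in [AB], and the smoothing is an easy case of the method of [GW]. We regard $f$ as the function $\sinh\operatorname{dist}(-,\widetilde C)$ on $\mathbb H$.

**5.1. Lemma.** *If $z$ is the middle point of a geodesic segment $[x,y]$ of length $2t$, then $f(x)+f(y)\ge2\cosh t\cdot f(z)$.*

**Proof.** Let $p,p'\in\widetilde C$ be the points closest to $x$ and $y$. By Reshetnyak's majorization theorem [Res], there are a convex, possibly degenerate, quadrangle $\bar x\bar y\bar p'\bar p$ in the plane of curvature $-1$ and a $1$-Lipschitz map from it to $\mathbb H$ that takes its sides isometrically onto those of $xyp'p$. Put $\bar f:=\sinh\operatorname{dist}(-,[\bar p,\bar p'])$, and let $\bar z$ be the middle point of $[\bar x,\bar y]$. Since $[p,p']\subset\widetilde C$,
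$$f(z)\le\bar f(\bar z),\qquad\bar f(\bar x)\le f(x),\qquad\bar f(\bar y)\le f(y).$$

So, it suffices to prove the inequality for $\bar f$. This function is the supremum of $0$ and of the hyperbolic sines $w$ of the signed distances to the lines supporting $[\bar p,\bar p']$. Each $w$ is linear in the hyperboloid model and hence satisfies $w(\bar x)+w(\bar y)=2\cosh t\cdot w(\bar z)$. Taking the supremum gives the inequality. ∎

**Proof of Lemma 4.2.** The function $\operatorname{dist}(-,\widetilde C)$ is Lipschitz and convex. Near a point outside $\widetilde C$, it is also an infimum of smooth functions $\operatorname{dist}(-,p)$ with uniformly bounded Hessians. So, in local coordinates, it is both semiconvex and semiconcave there, and hence of class $C^{1,1}$. Its gradient has length $1$, which gives $|\nabla f|=\sqrt{1+f^2}$.

By Lemma 5.1, $\operatorname{Hess}f\ge f\mathbf g$ almost everywhere outside $\widetilde C$. In a chart with Christoffel symbols $\Gamma_{kl}^m$, this reads
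$$(\partial_k\partial_lf)\ge\Big(f\mathbf g_{kl}+\sum_m\Gamma_{kl}^m\partial_mf\Big).$$
The right-hand side is continuous. Therefore, on a compact subset of the chart, the convolutions of $f$ with mollifiers of radius $1/j$ tend to $f$ in $C^1$ and have Hessian at least $\big(f-o(1)\big)\mathbf g$.

Choose finitely many smooth functions $\chi_a\ge0$, compactly supported in charts of $M\setminus C$, with $\sum_a\chi_a=1$ near $P$. Let $f_{a,j}$ be the convolution in the chart of $\chi_a$, and put $f_j:=\sum_a\chi_af_{a,j}$. Then $f_j\to f$ in $C^1$ near $P$. Since $\sum_ad\chi_a=0$ and $\sum_a\operatorname{Hess}\chi_a=0$ there,
$$\operatorname{Hess}f_j=\sum_a\chi_a\operatorname{Hess}f_{a,j}+2\sum_ad\chi_a\odot d(f_{a,j}-f)+\sum_a(f_{a,j}-f)\operatorname{Hess}\chi_a,$$
where $\odot$ is the symmetric product. The first sum is at least $\big(f-o(1)\big)\mathbf g$, and the other two tend to $0$ uniformly on $P$. ∎
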